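\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}{Theorem}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{crl}[dfn]{Corollary}
\newtheorem{prop}[dfn]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Flat bundles and the Serre problem for bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the bounded domains for which the Serre problem has a positive answer.
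A bounded Stein domain $D$ is the fiber of a non-Stein bundle over a Stein manifold
if and only if there are a finite set $S\subset\Aut(D)$, a compact set $K$, and a family
of compact sets $H$, not all contained in one compact set, such that
$$\|f\|_H^2\leq \|f\|_K\,\|f\|_{SH}\quad\text{for all } f\in\mathcal O(D).$$
The same criterion holds for Kobayashi hyperbolic Stein fibers, and for flat bundles with
an arbitrary Stein fiber.

\smallskip
As applications, we:\\
-- construct a bounded domain in $\C^2$ that is a counterexample to the Serre problem,
although no single automorphism of it produces a non-Stein bundle;\\
-- express the critical modulus for bundles over annuli in terms of the fiber, for every
automorphism of every Stein manifold.
\end{abstract}
\maketitle

\noindent
Denote by $\cS$ the class of Stein manifolds $D$ such that every locally trivial holomorphic
bundle with fiber $D$ and Stein base has a Stein total space. Serre asked whether $\cS$
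contains every Stein manifold. Skoda found that it does not contain $\C^2$ (\cite{Sko}).

The class $\cS$ contains open Riemann surfaces (Mok \cite{Mok}), bounded hyperconvex domains
(Stehl\'e \cite{Steh}), and bounded Stein domains with $b_1=0$ (Siu \cite{Siu}).
On the other hand, C\oe ur\'e and L\oe b constructed a bounded Stein Reinhardt domain in $\C^2$
that lies outside $\cS$ (\cite{CL}; see \cite{Zaf1} and \cite{Pre} for the geometry of their bundle).

Necessary and sufficient conditions are known for several classes of Reinhardt domains
(\cite{PZ}, \cite{OZ}, \cite{Zaf2}, \cite{Kos}). In particular Zaffran proved in \cite{Zaf2} that,
for a Stein Reinhardt domain in $(\C^*)^d$ invariant under the monomial map given by
$M\in GL_d(\Z)$, the associated bundle over the annulus of modulus $m$ is Stein exactly when
$m\log\rho(M)\leq 2\pi^2$. Here $\rho(M)$ is the larger of the spectral radii of $M^{\pm1}$.
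That paper ends with two problems on bounded domains, both open already in $\C^2$ (see also \cite{CZ}):
to characterize those which are not in $\cS$, and to decide whether there are counterexamples
of another kind than that of C\oe ur\'e and L\oe b.

\smallskip
This paper answers both. The characterization involves only the functions and the automorphisms
of $D$, and it assumes nothing about the symmetries, the boundary or the topology of $D$.

\section{Setting and results}\noindent
Fibers and bases are connected complex manifolds. Plurisubharmonic (psh) functions are
assumed continuous, and $\|f\|_L$ stands for $\sup_L|f|$.

\medskip
Let $D$ and $B$ be Stein manifolds, and let $\pi:\wt B\to B$ be the universal cover, with group
$\Gamma$. A homomorphism $\alpha:\Gamma\to\Aut(D)$ defines the action
$\gamma.(w,z)=(\gamma w,\alpha(\gamma)z)$ on $\wt B\times D$. The quotient
$$p:E=\frac{\wt B\times D}{\Gamma}\longrightarrow B$$
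is the {\em flat bundle} with fiber $D$ and monodromy $\alpha$. We write $q:\wt B\times D\to E$
for the quotient map.

For $S\subset\Aut(D)$ and $H\subset D$, put $SH=\bigcup_{g\in S}g(H)$.

\begin{dfn}
Let $0<\theta<1$. A finite set $S\subset\Aut(D)$ is {\em $\theta$-expanding} if there are a compact set
$K\subset D$ and a family of compact sets $H\subset D$, whose union is not relatively compact,
such that each $H$ satisfies
\begin{equation}\label{three}
\|f\|_H\leq\|f\|_K^{1-\theta}\,\|f\|_{SH}^{\theta}\qquad\text{for all } f\in\mathcal O(D).
\end{equation}
\end{dfn}

This is a three-circles inequality in which the outer circle is replaced by finitely many
translates of the middle one. For example, let $D=(\C^*)^d$ and let $g$ be the monomial map of a matrix with a
real eigenvector $v$ of eigenvalue $\rho>1$. The tori $H_r=\{\log|z|=rv\}$ satisfy $gH_r=H_{\rho r}$,
and $\log\|f\|_{H_r}$ is convex in $r$. So $\{g\}$ is $1/\rho$-expanding, with $K=H_0$.

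If $S$ contains the identity, then $\|f\|_H\leq\|f\|_{SH}$, so (\ref{three}) remains true when $\theta$ is increased.

\begin{MainTheorem}
Let $D$ be a Stein manifold, let $G$ be a subgroup of $\Aut(D)$, and fix $0<\theta<1$.
All flat bundles with fiber $D$, Stein base and monodromy in $G$ are Stein
if and only if no finite subset of $G$ is $\theta$-expanding.
\end{MainTheorem}

\noindent
In particular the condition does not depend on $\theta$. The ``only if'' part is proved in
Sect.~\ref{only_if}, using as bases quotients of high-dimensional balls by free groups.
The ``if'' part is proved in Sect.~\ref{if}, by means of the local maximum principle.

\subsection{Case of a bounded $D$.}
By a theorem of Royden \cite{Roy}, every holomorphic bundle with Kobayashi hyperbolic fiber is flat.
Taking $G=\Aut(D)$ and $\theta=1/2$, we get the

\begin{thm}\label{bounded}
Let $D$ be a bounded Stein domain in $\C^d$, or any Kobayashi hyperbolic Stein manifold.
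Then $D\notin\cS$ if and only if there are a finite set $S\subset\Aut(D)$, a compact set $K\subset D$,
and compact sets $H_1,H_2,\ldots\subset D$ whose union is not relatively compact, such that
$$\|f\|_{H_\nu}^2\leq\|f\|_K\,\|f\|_{SH_\nu}\qquad\text{for all $\nu$ and all } f\in\mathcal O(D).$$
\end{thm}

Each of the bounded counterexamples in \cite{CL}, \cite{PZ}, \cite{OZ} and \cite{Zaf2} is caused by
one automorphism. One might hope that a single automorphism always suffices in
Theorem~\ref{bounded}. This fails in dimension two.

\begin{thm}\label{example}
There is a bounded Stein domain $D\subset\C^2$ such that $D\notin\cS$, but every bundle with fiber $D$,
Stein base and cyclic monodromy group is Stein. In particular, every bundle with fiber $D$
over an annulus, the punctured disk or $\C^*$ is Stein.
\end{thm}

\noindent
The domain is explicit (Sect.~\ref{proof_example}). It is tiled by the action of the group generated by the birational maps
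$$(t,x)\mapsto(t^2x^3,\,tx^2)\qquad\text{and}\qquad(t,x)\mapsto\Big(1+\frac{x}{t-1},\,x\Big).$$
The first one is monomial, with spectral radius $2+\sqrt3$, and yet it gives a Stein bundle over $\C^*$.
The proof uses both directions of the Main Theorem.

\subsection{Remark: Exhaustions of slow growth.}
By Bremermann's theorem \cite{Bre}, a psh function $u$ on a Stein manifold is, on each compact set,
a uniform limit of finite maxima $\max_j c_j\log|f_j|$, with $c_j>0$ and $f_j$ globally holomorphic.
Hence (\ref{three}) implies
\begin{equation}\label{three_psh}
\max_H u\leq(1-\theta)\max_K u+\theta\max_{SH}u\qquad\text{for all psh $u$ on $D$.}
\end{equation}
If $D$ is hyperconvex, with bounded exhaustion $u<0$, this confines $H$ to the compact set
$\{u\leq(1-\theta)\max_Ku\}$. So Theorem~\ref{bounded} contains Stehl\'e's result quoted above.
For unbounded exhaustions we have the following test, where $S^n$ is the set of products of $n$ elements of $S$.

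\begin{prop}\label{growth}
Let $u\geq0$ be a psh exhaustion of $D$, let $S\subset\Aut(D)$ be finite, and let $a\geq0$. Assume that
for every compact $L\subset D$,
$$\limsup_{n\to\infty}\frac1n\log\max_{S^nL}(1+u)\leq a.$$
Then $S$ is not $\theta$-expanding for any $\theta<e^{-a}$.
\end{prop}
\begin{proof}
Let $H$ satisfy (\ref{three}). Apply (\ref{three_psh}) to $u\circ g$ for all $g\in S^j$, and iterate:
$$\max_Hu\leq(1-\theta)\sum_{j=0}^{n-1}\theta^j\max_{S^jK}u+\theta^n\max_{S^nH}u.$$
As $n\to\infty$ the last term tends to $0$ and the series converges.
So $\max_Hu$ has a bound independent of $H$.
\end{proof}

\subsection{Case of an annulus.}
Let $0<m<\infty$. The annulus $A_m=\{1<|\zeta|<e^m\}$ is the quotient of the strip
$\wt A_m=\{|\im w|<m/4\pi\}$ by $w\mapsto w+1$. For a Stein manifold $D$ and $\varphi\in\Aut(D)$,
let $E_m(D,\varphi)$ be the flat bundle over $A_m$ with monodromy $\varphi$. Put
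$\Phi_n=\{\varphi^j:|j|\leq n\}$ and
$$\lambda(\varphi)=\sup\Big\{\frac1n\log\frac1\theta\ \Big|\ n\geq1,\ \Phi_n\text{ is $\theta$-expanding}\Big\}\in[0,\infty],$$
with the convention $\sup\emptyset=0$.

\begin{thm}\label{annulus}
$E_m(D,\varphi)$ is Stein if and only if $\ m\,\lambda(\varphi)\leq2\pi^2$.
\end{thm}

\noindent
The proof is in Sect.~\ref{proof_annulus}. In these terms, the theorem of \cite{Zaf2} says that
$\lambda=\log\rho(M)$ for monomial maps of Reinhardt domains. Here is another case where $\lambda$ can be computed.
For particular automorphisms of $\C^2$, a result of this type goes back to Demailly \cite{Dem}.

\begin{crl}
Let $\varphi$ be a composition of generalized H\'enon maps of $\C^2$, of degree $\delta\geq2$.
Then $E_m(\C^2,\varphi)$ is Stein if and only if $m\log\delta\leq2\pi^2$.
\end{crl}
\begin{proof}
The Green functions $G^\pm\geq0$ of $\varphi$ are psh, they are pluriharmonic where positive,
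$G^\pm\circ\varphi=\delta^{\pm1}G^\pm$, and $\max(G^+,G^-)$ is an exhaustion (\cite{BS}).
Proposition~\ref{growth} gives $\lambda(\varphi)\leq\log\delta$.

The map $\varphi$ has a saddle cycle (\cite{BLS}). Its unstable set $W$ is a finite union of
nonconstant entire curves $\xi:\C\to\C^2$, on which $G^-=0$. Let $H_r$ be the closure of
$W\cap\{G^+\leq r\}$. These sets are compact, their union is unbounded, and $\varphi H_r=H_{\delta r}$.
On the open set $\{0<G^+\circ\xi<\delta r\}$, whose complement has interior points,
$G^+\circ\xi$ is harmonic and $f\circ\xi$ is bounded. The two-constants theorem gives (\ref{three})
with $H=H_r$, $K=H_0$, $S=\Phi_1$ and $\theta=1/\delta$. So $\lambda(\varphi)\geq\log\delta$.
\end{proof}

\section{Main Proofs.}

\subsection{Proof of the ``only if'' part of the Main Theorem.}\label{only_if}
We start from an expanding set and build a non-Stein bundle.
Let $\BB^N$ be the unit ball of $\C^N$, with its invariant distance normalized by
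$\dist(0,w)=\log\frac{1+|w|}{1-|w|}$.

\begin{prop}\label{hull}
Let $\Gamma$ act freely and properly discontinuously on $\BB^N$ by automorphisms, and let $\alpha:\Gamma\to\Aut(D)$
be a homomorphism. Let $\Sigma\subset\Gamma$ be finite, with $\dist(0,\gamma0)\leq\ell$ for all $\gamma\in\Sigma$.
If $S=\alpha(\Sigma)$ is $\theta$-expanding and $\theta e^\ell<1$, then $E=(\BB^N\times D)/\Gamma$
is not holomorphically convex.
\end{prop}
\begin{proof}
Put $r=\tanh\frac R2$ and $r_1=\tanh\frac{R-\ell}2$. As $R\to\infty$, the ratio $\log r_1/\log r$
tends to $e^\ell$. So we can fix $R$ with $r<r_1^\theta$, and then $r_2<1$ with
$$r<r_1^\theta r_2^{1-\theta}.$$
Let $K$ and $H$ satisfy (\ref{three}). View $F\in\mathcal O(E)$ as an invariant function on
$\BB^N\times D$, and put $\mu(s,L)=\sup\{|F(w,z)|:|w|\leq s,\ z\in L\}$.
We have $F(w,\alpha(\gamma)z)=F(\gamma\inv w,z)$, and for $\gamma\in\Sigma$ the map $\gamma\inv$ sends
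$\{|w|\leq r_1\}$ into $\{|w|\leq r\}$. Therefore
$$\mu(r_1,SH)\leq\mu(r,H).$$
For a unit vector $e\in\C^N$, expand $F(\zeta e,z)=\sum_kf_k(z)\zeta^k$. By (\ref{three}) and Cauchy's estimates,
$$\|f_k\|_H\leq\mu(r_2,K)^{1-\theta}\,\mu(r_1,SH)^\theta\,\big(r_1^\theta r_2^{1-\theta}\big)^{-k}.$$
Summing over $k$ for $|\zeta|\leq r$ gives $\mu(r,H)\leq c\,\mu(r_2,K)^{1-\theta}\mu(r,H)^\theta$,
with $c$ independent of $F$. Thus $\mu(r,H)\leq c^{1/(1-\theta)}\mu(r_2,K)$.
Applying this to the powers of $F$ removes the constant.

So the holomorphic hull of the compact set $q(\{|w|\leq r_2\}\times K)$ contains all the sets $q(\{0\}\times H)$.
These lie in one fiber, and their union is not relatively compact in it. The hull is therefore not compact.
\end{proof}

To use this we need free groups whose generators move the origin very little.
The Margulis lemma forbids this in any fixed dimension. That the Margulis constant tends to $0$
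as the dimension grows was observed by Kapovich (see \cite{Bel}), and the Steinness of quotients of the ball by real
hyperbolic groups is known from \cite{BuSh} and \cite{Che}. We include a direct proof of what we need.

\begin{lem}\label{ball}
Let $\Gamma$ be the free group on $a_1,\dots,a_k$, and let $\ell>0$. For some $N$, there is a free and properly discontinuous
action of $\Gamma$ on $\BB^N$ by automorphisms such that $\dist(0,a_i0)=\ell$ for all $i$ and $\BB^N/\Gamma$ is Stein.
\end{lem}
\begin{proof}
Put $c=\cosh\frac\ell2$, $s=\sinh\frac\ell2$ and $b=\frac{1+c}2>1$. Choose an integer $n_0$ with $c-sb^{-n_0}\geq b$.
Free groups are residually finite, so $\Gamma$ has a finite quotient $\bar\Gamma$ in which no nonempty reduced word of
length at most $n_0+1$ is trivial. Let $I=\bar\Gamma\times\{1,\dots,k\}$ be the set of edges of its Cayley graph,
where $(h,i)$ joins $h$ to $h\bar a_i$. Let $N=|I|$.

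Use coordinates $x_0$, $(x_e)_{e\in I}$ on $\R^{1+N}$. A real matrix preserving $x_0^2-\sum x_e^2$ acts on $\BB^N$
through the affine coordinates $w_e=x_e/x_0$. Let $T_e$ act by $(x_0,x_e)\mapsto(cx_0+sx_e,\ sx_0+cx_e)$,
the other coordinates being fixed. Let $P(\gamma)$ be the permutation of the coordinates $x_e$ given by the
left action of $\gamma$ on $I$, so that $P(\gamma)T_eP(\gamma)\inv=T_{\gamma e}$. We let $a_i$ act by $T_{(1,i)}P(a_i)$.
Then $|a_i0|=\tanh\frac\ell2$, as required.

A reduced word $\gamma$ of length $n$ acts by $T_{e_1}^{\pm1}\cdots T_{e_n}^{\pm1}P(\gamma)$,
where $e_1,\dots,e_n$ are the successive edges of the path that it traces in the Cayley graph.
By the choice of $\bar\Gamma$, if $e_j=e_{j'}$ and $j\neq j'$, then $|j-j'|>n_0$.
Apply the factors $T_e^{\pm1}$ one after the other to the vector $(1,0,\dots,0)$, which is fixed by $P(\gamma)$.
We claim that each of them multiplies $x_0$ by at least $b$. Indeed, just before $T_e^{\pm1}$ is applied,
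either $x_e=0$, or $x_e$ has not changed during the last $n_0$ steps. As $|x_e|\leq x_0$ at all times,
induction gives $|x_e|\leq b^{-n_0}x_0$ at this moment. So $x_0$ gets multiplied by at least $c-sb^{-n_0}\geq b$.
It follows that $1-|\gamma0|^2=x_0^{-2}\leq b^{-2n}$. Hence the action is properly discontinuous,
and it is free because $\Gamma$ has no torsion.

The function
$$\psi(w)=\log\frac{|1-\sum w_e^2|}{1-|w|^2}$$
is smooth, nonnegative and $\Gamma$-invariant, and $\omega=i\partial\bar\partial\psi$ is the invariant K\"ahler form of the ball.
Let $\tau$ be the convolution of the $1$-Lipschitz function $\dist(\,\cdot\,,\Gamma0)$ with a smooth
$\Aut(\BB^N)$-invariant probability kernel supported at bounded distance from the diagonal. Then $\tau$ is $\Gamma$-invariant,
$\tau-\dist(\,\cdot\,,\Gamma0)$ is bounded, and by homogeneity $i\partial\bar\partial\tau\geq-A\omega$ for some $A>0$.
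So $\tau+(A+1)\psi$ is a strictly psh exhaustion of $\BB^N/\Gamma$.
\end{proof}

Now let $S=\{g_1,\dots,g_k\}\subset G$ be $\theta$-expanding. Apply Lemma~\ref{ball} with $\ell<\log(1/\theta)$
and put $\alpha(a_i)=g_i$. By Proposition~\ref{hull}, the resulting flat bundle over the Stein manifold
$\BB^N/\Gamma$ is not Stein.\hfill$\square$

\subsection{Proof of the ``if'' part of the Main Theorem.}\label{if}
We start from a flat bundle $p:E\to B$ that is not Stein, and look for an expanding set in its monodromy group.
Fix smooth strictly psh exhaustions $\beta$ of $B$ and $\sigma$ of $D$.

{\em Outline of the proof:} we show that $E$ contains arbitrarily large compact sets $X$ which obey the local
maximum principle outside one fixed compact set (Lemma~\ref{criterion}). The sets $H$ are obtained by projecting $X$ to the fiber.
The inequality (\ref{three}) comes from the maximum principle on $X$, applied with the help of a slowly decreasing psh function
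on $\wt B$ (Lemma~\ref{decay}).

\medskip
{\bf Vocabulary.} Let $X\subset E$ be compact. We call $x\in X$ a {\em peak point} of $X$ if there is a smooth strictly psh
function $v$ near $x$ such that $v|_X$ has a local maximum at $x$.

\medskip
After subtracting from $v$ a small multiple of $|\cdot-x|^2$ and adding a constant, we can then find coordinate balls
$V'\Subset V$ centered at $x$, as small as we wish, such that $v$ is strictly psh near $\overline V$ and
\begin{equation}\label{peak}
v(x)>0,\qquad v<0\ \text{ on }X\cap(\overline V\setminus V').
\end{equation}

\begin{lem}\label{exists_peak}
Every nonempty compact set $X\subset E$ has a peak point. If all peak points of $X$ lie in a compact set $C$,
then $\beta\circ p\leq\max_C\beta\circ p$ on $X$.
\end{lem}
\begin{proof}
Let $b$ be a point where $\beta|_{p(X)}$ is maximal. Let $V$ be a small coordinate ball centered at $b$,
with coordinate $w$, and trivialize $E$ near $\overline V$. For $0<\delta'\ll\delta\ll1$, the function
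$\beta(w)-\delta|w|^2+\delta'\sigma(z)$ is strictly psh, and its maximum on $X\cap p\inv(\overline V)$ is not attained over $\partial V$.
So $X$ has a peak point over $V$. As $V$ is arbitrarily small, both statements follow.
\end{proof}

The gluing arguments in the next lemma are those behind Rossi's local maximum principle \cite{Ros}
and the minimal kernels of S\l odkowski and Tomassini \cite{ST}.

\begin{lem}\label{criterion}
Assume that for every compact $C\subset E$ there is a compact $C^*\subset E$ that contains every compact set
whose peak points all lie in $C$. Then $E$ is Stein.
\end{lem}
\begin{proof}
{\em Step 1: every compact $L\subset E$ has a strictly psh function on a neighborhood.}
Consider the smooth functions that are psh near $L$. Let $X$ be the compact set of points of $L$ at which none of them is strictly psh.
By taking finite sums, we see that any compact subset of $L\setminus X$ lies in the set where one of them is strictly psh.
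So it is enough to show that $X$ is empty.

If not, $X$ has a peak point $x$. Take $v,V,V'$ as in (\ref{peak}). Let $\eta$ be a cutoff function with support in $V$, equal to $1$ near $\overline{V'}$.
Let $\chi$ be smooth and convex on $\R$, zero on $(-\infty,0]$, with $\chi'>0$ on $(0,\infty)$.
The function $\eta\,\chi(v)$, extended by zero, is strictly psh at $x$. It is psh outside the compact set
$Z=(\overline V\setminus V')\cap\{v\geq0\}$, which does not meet $X$. Add to it a large multiple of a smooth function that is psh near $L$
and strictly psh on $L\cap Z$. The sum is psh near $L$ and strictly psh at $x$, a contradiction.

\smallskip
{\em Step 2: let $C\subset L$ and $Z\subset L\setminus C^*$ be compact. There is a function $\psi\geq0$, psh near $L$,
that vanishes on $C$ and is positive on $Z$.}
Let $\mathcal P$ be the cone of nonnegative functions that are psh near $L$ and vanish on $C$.
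Let $X\subset L$ be their common zero set. It is enough to show that $X\subset C^*$, hence that all peak points of $X$ are in $C$.

Suppose that $x\notin C$ is a peak point, and take $v,V$ as in (\ref{peak}) with $\overline V\cap C=\emptyset$.
The compact set $L\cap\partial V\cap\{v\geq0\}$ does not meet $X$, so some $\psi\in\mathcal P$ satisfies $\psi>v$ on $L\cap\partial V$.
The function equal to $\max(\psi,v)$ in $V$ and to $\psi$ outside $V$ belongs to $\mathcal P$ and is positive at $x$, a contradiction.

\smallskip
{\em Step 3.} Exhaust $E$ by compact sets $C_j$ with $C_j\subset C_j^*\subset\operatorname{int}C_{j+1}$.
Step 2 gives $\psi_j\geq0$, psh near $C_{j+3}$, zero on $C_j$, and positive on $C_{j+3}\setminus\operatorname{int}C_{j+1}$.
Multiplying by constants in succession, we arrange that $\psi_j\geq j$ on this last set and that $\psi_{j+1}>\psi_j$ on $\partial C_{j+3}$. Then
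$$\psi(x)=\max\{\psi_j(x)\ |\ j\text{ such that }x\in C_{j+3}\}$$
is a psh exhaustion of $E$. By Step 1 there is a strictly psh function $v$ near $\{\psi\leq c\}$, and $v+1/(c-\psi)$
is a strictly psh exhaustion of $\{\psi<c\}$. By \cite{Nar}, the sets $\{\psi<c\}$ are Stein, and each of them is Runge in the larger ones.
By \cite{Stein}, their union $E$ is Stein.
\end{proof}

Since our $E$ is not Stein, there are a compact set $C$ and a family $\mathcal X$ of nonempty compact sets, with all their peak points in $C$,
whose union is not relatively compact. Let $c=\max_C\beta\circ p$, and let $B_0$ be a compact subset of $B$ containing $\{\beta\leq c\}$.
By Lemma~\ref{exists_peak}, every $X\in\mathcal X$ lies over $B_0$. Put $\wt B_0=\pi\inv(B_0)$, and let $Q\subset\wt B_0$ be compact with $\pi(Q)=B_0$.

\begin{lem}\label{decay}
Let $V\Subset\wt B$ be an open set containing $Q$. Let $\Sigma\subset\Gamma$ be finite, with $1\in\Sigma$ and
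$\overline V\cap\wt B_0\subset\Sigma Q$. Assume that there is a smooth psh function $h$ near $\overline V\cap\wt B_0$ such that
$$h\leq0\ \text{ on }\overline V\cap\wt B_0,\qquad h\geq-\theta\ \text{ on }Q,\qquad h\leq-1\ \text{ on }\partial V\cap\wt B_0.$$
Then $S=\alpha(\Sigma)$ is $\theta$-expanding.
\end{lem}
\begin{proof}
The restriction of $q$ to $Q\times D$ is proper. So for a compact set $X\subset p\inv(B_0)$, the set
$$H(X)=\{z\in D\ |\ q(w,z)\in X\text{ for some }w\in Q\}$$
is compact. Moreover,
\begin{equation}\label{cover}
X\subset q\big(Q\times H(X)\big)\quad\text{and}\quad q\inv(X)\cap(\overline V\times D)\subset\overline V\times SH(X).
\end{equation}
By the first inclusion, the union of the sets $H(X)$, $X\in\mathcal X$, is not relatively compact.
We show that each $H=H(X)$ satisfies (\ref{three}) with $K=SH(C)$.

Let $u$ be a smooth psh function on $D$. Put $a=\max_Ku$ and $b=\max_{SH}u$. If $b\leq a$, then (\ref{three_psh}) holds because $H\subset SH$.
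Assume $b>a$, and for $\delta>0$ consider the strictly psh function
$$v(w,z)=u(z)+(b-a)h(w)+\delta\big(\sigma(z)+\beta(\pi w)\big).$$
Let $(w,z)$ be a point where $v$ is maximal on the compact set $q\inv(X)\cap(\overline V\times D)$.

If $w\in\partial V$, then $z\in SH$ by (\ref{cover}), and $v(w,z)\leq b-(b-a)+O(\delta)$.

If $w\in V$, then $q(w,z)$ is a peak point of $X$, so it lies in $C$. By (\ref{cover}) applied to $C$ we get $z\in K$,
and again $v(w,z)\leq a+O(\delta)$.

Evaluating $v$ at the points over $Q$ and letting $\delta\to0$, we find $u\leq a+\theta(b-a)$ on $H$. This is (\ref{three_psh}) for $u$.
Finally take $u=\frac12\log(|f|^2+\delta)$ and let $\delta\to0$ to obtain (\ref{three}).
\end{proof}

It remains to construct $h$. Take $B_0=\{\beta\leq c\}$. Choose a smooth function $\eta\geq0$ with compact support in $\wt B$,
such that $\sum_\gamma\eta\circ\gamma\inv=1$ near $\wt B_0$. Put $Z=Q\cup\operatorname{supp}\eta$, and let
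$\Sigma_0$ be the finite symmetric set $\{\gamma\ |\ \gamma Z\cap Z\neq\emptyset\}$. Let $|\gamma|$ be the word length with respect to $\Sigma_0$,
infinite outside the subgroup generated by $\Sigma_0$. Define
$$\chi_n=\sum_{\gamma\in\Gamma}a_n(\gamma)\,\eta\circ\gamma\inv,\qquad a_n(\gamma)=\max\Big(0,\,1-\frac{|\gamma|}n\Big).$$
This function has compact support, and $\chi_n\leq1$ on $\wt B_0$. Near any point of $\gamma Q$,
$$\chi_n=a_n(\gamma)+\sum_{s\in\Sigma_0}\big(a_n(\gamma s)-a_n(\gamma)\big)\,\eta\circ(\gamma s)\inv,$$
and the coefficients in this sum are at most $1/n$ in absolute value. Hence $\chi_n\geq1-1/n$ on $Q$.
Also, as $\beta\circ\pi$ is invariant and strictly psh, there is an $A>0$, independent of $n$, such that
$$h=\chi_n-1+\frac An(\beta\circ\pi-c)$$
is strictly psh near $\wt B_0$. We have $h\leq0$ on $\wt B_0$, and $h\leq-1$ on $\wt B_0\setminus\operatorname{supp}\chi_n$.
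For large $n$ we also have $h\geq-\theta$ on $Q$. So Lemma~\ref{decay} applies to any relatively compact open neighborhood $V$ of
$Q\cup\operatorname{supp}\chi_n$. This completes the proof of the Main Theorem.\hfill$\square$

\subsection{Proof of Theorem \ref{example}.}\label{proof_example}
The domain of C\oe ur\'e and L\oe b is a punctured neighborhood of an infinite chain of rational curves (\cite{Zaf1}).
The idea here is to replace the chain by a trivalent tree; compare the coverings of punctured surface singularities in \cite{CT}.
The proof below uses only explicit inequalities.

\medskip
{\bf The domain.} Fix $\eps=1/100$. In coordinates $(t,x)$ on $(\C^*)^2$, let
$$M(t,x)=(t^2x^3,\,tx^2),\quad M\inv(t,x)=\Big(\frac{t^2}{x^3},\,\frac{x^2}t\Big),\quad J(t,x)=\Big(1+\frac x{t-1},\,x\Big).$$
Note that $J^2=\mathrm{id}$. Let $G$ be the free product $\langle M\rangle*\langle J\rangle\simeq\Z*\Z/2$.
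We write its elements $g$ as reduced words, of length $|g|$, in the three {\em letters} $M,M\inv,J$.

The set $U=\{0<|x|<\eps,\ t\neq0,1\}$ is the union of its subsets
\begin{gather*}
\Pi=\big\{|x|\leq|t|\leq|x|\inv,\ |t-1|\geq|x|^{1/2}\big\},\\
W_M=\{|t|\leq|x|\},\qquad W_{M\inv}=\{|t|\geq|x|\inv\},\qquad W_J=\{|t-1|\leq|x|^{1/2}\}.
\end{gather*}
The three sets $W_s$ are disjoint, and each of them meets $\Pi$ along one {\em face}.
The formulas show directly that for each letter $s$:
\begin{itemize}
\item $s$ maps the face $\Pi\cap W_{s\inv}$ onto the face $\Pi\cap W_s$;
\item $s$ maps $\Pi$ and the two sets $W_{s'}$, $s'\neq s\inv$, into $W_s$, without increasing $|x|$;
\item if $s=M^{\pm1}$, then on these two sets $W_{s'}$ we have $|t|^{\pm1}\leq2$, hence $|x\circ s|\leq2|x|^2\leq|x|^{3/2}$.
\end{itemize}
By induction, if $g\neq1$ has leftmost letter $s$, then
\begin{equation}\label{pingpong}
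g\Pi\subset W_s,\qquad|x\circ g|\leq|x|^{\kappa(g)}\ \text{ on }\Pi,\quad\text{where }\kappa(g)=(3/2)^{\lfloor(|g|-1)/2\rfloor}.
\end{equation}
We define
$$D=\bigcup_{g\in G}g\Pi\ \subset U,$$
and we call the sets $g\Pi$ {\em tiles}. The group $G$ acts faithfully on $D$.
Since $\Pi$ is connected and meets each $s\Pi$, the set $D$ is connected. As $D$ is $M$-invariant, it is contained in the Reinhardt domain
$$R=\big\{(t,x)\in(\C^*)^2\ \big|\ |x|<\eps,\ |tx^2|<\eps,\ |x^2/t|<\eps\big\}.$$
So $D$ is bounded in the coordinates $(z_1,z_2)=(x,tx^2)$.

\begin{lem}\label{local}
Every point of the closure of $\Pi$ in $(\C^*)^2$ has a neighborhood in which $D$ coincides with $R$, and is covered by $\Pi$ and the three tiles $s\Pi$.
Hence $D$ is open, and each compact subset of $D$ is covered by finitely many tiles.
\end{lem}
\begin{proof}
Let $z_0$ be such a point, and let $z\in R\setminus\Pi$ be close to $z_0$. Then $z\in W_s$ for some $s$, and $z_0$ is in the closure of the
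corresponding face. So $s\inv z_0$ is in the closure of the face $\Pi\cap W_{s\inv}$, where the two other inequalities defining $\Pi$ are strict.
These two inequalities therefore hold at $s\inv z$. The remaining one holds because $z\in W_s$, and $|x(s\inv z)|<\eps$ because $z\in R$.
Thus $s\inv z\in\Pi$.
\end{proof}

By (\ref{pingpong}) and Lemma~\ref{local}, the two maxima
$$\psi=\max_{g\in G}\log|x\circ g|\qquad\text{and}\qquad\tau=\max_{g\in G}\ |g|\,|x\circ g|$$
involve locally only finitely many terms, so they are psh on $D$. The function $\psi$ is $G$-invariant and equals $\log|x|$ on $\Pi$. The function $\tau$ satisfies
\begin{equation}\label{tau}
\tau\geq|g|\,e^{\psi}\ \text{ on }g\Pi,\qquad\tau\circ g\leq\tau+\eps|g|.
\end{equation}

\medskip
{\bf Exhaustions.} The Cayley graph of $G$, with edges $\{g,gs\}$, is a trivalent tree.

\begin{lem}\label{exhaustion}
Let $\Lambda$ be a bi-infinite geodesic of this tree. There is a psh exhaustion $u\geq0$ of $D$ such that
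$u\circ g\leq u+\eps|g|$ for all $g\in G$ that preserve $\Lambda$. In particular $D$ is Stein.
\end{lem}
\begin{proof}
Consider the following holomorphic functions on $U$:
$$P_J=\frac{t^2}{(t-1)^4x^3},\qquad P_{M\inv}=\frac{t^2(t-1)^3}{x^3},\qquad P_M=\frac{(t-1)^3}{t^5x^3}.$$
We claim that for some constant $C_0>0$:
\begin{enumerate}
\item[(a)] $|P_s|\geq1/(32|x|)$ on $\Pi\cup W_s$;
\item[(b)] $|P_s|\leq C_0$ on $g\Pi$, if $|g|\geq2$ and the leftmost letter of $g$ is not $s$.
\end{enumerate}
Statement (a) is clear on $W_s$. On $\Pi$, for $P_J$ use $|t|^2/|t-1|^4\geq\frac1{16}\min(|t|,|t|\inv)^2\geq\frac1{16}|x|^2$.
For $P_{M\inv}$, use $|t|\geq|x|$ when $|t|\leq1/2$, and $|t-1|\geq|x|^{1/2}$ otherwise.
For $P_M$, use $|t|\leq|x|\inv$ when $|t|\geq2$, and $|t-1|\geq|x|^{1/2}$ otherwise.

For (b), let $z=(t,x)\in g\Pi$, and let $s'$ be the leftmost letter of $g$. Then $z=s'z'$, where $z'\in W_{s''}$ for a letter $s''\neq{s'}\inv$.
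Let $t'$ be the first coordinate of $z'$.
If $s'=M$, then $|t|<\eps$ and $|t^2/x^3|=|t'|\leq2$.
If $s'=M\inv$, then $|t|>1/\eps$ and $|t^2x^3|=|t'|\geq1/2$.
If $s'=J$, then $|t-1|=|x|/|t'-1|\leq2|x|$.
In each case the two functions $P_s$ with $s\neq s'$ are bounded.

For a vertex $v\in\Lambda$, let $s(v)$ be the letter such that $vs(v)\notin\Lambda$. Put
$$\Psi=\max\Big(C_0,\ \sup_{v\in\Lambda}\big|P_{s(v)}\circ v\inv\big|\Big).$$
Consider a tile $g\Pi$, and let $v_0$ be the vertex of $\Lambda$ nearest to $g$.
If $v\in\Lambda$ is at distance at least $2$ from $v_0$, then $v\inv g$ has length at least $2$ and does not begin with $s(v)$.
By (b), such a $v$ does not contribute to $\Psi$ on $g\Pi$. So $\Psi$ is locally a finite maximum, hence psh.
Next, $v_0\inv g$ is trivial or begins with $s(v_0)$, so (a) gives $\Psi\geq e^{-\psi}/32$.
Finally, $\Psi$ is invariant under the elements of $G$ that preserve $\Lambda$.

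Now take
$$u=\frac1{\log\eps-\psi}+\Psi+\tau.$$
On a sublevel set of $u$, the first two terms confine $\psi$ to a compact interval $I\subset(-\infty,\log\eps)$.
By (\ref{tau}), this sublevel set is then covered by finitely many translates of the compact set $\Pi\cap\{\log|x|\in I\}$.
So $u$ is an exhaustion. The bound on $u\circ g$ also follows from (\ref{tau}).
\end{proof}

\medskip
{\bf An expanding set.} For $0<r<\eps^2$, let $Y_r$ be the set of points of $U$ such that
$$|x|=r,\qquad r^{5/4}\leq|t|\leq r^{-5/4},\qquad r^{5/4}\leq|t\circ J|\leq r^{-5/4}.$$
We check that $Y_r\subset D$. As $Y_r$ is $J$-invariant, it suffices to consider a point $z\in Y_r\setminus\Pi$ with $|t-1|\geq r^{1/2}$.
If $|t|>1/r$, then $Mz=(t',x')$ satisfies $|x'|<|t'|\leq r^{1/2}<\eps$, so $Mz\in\Pi$.
If $|t|<r$, then $M\inv z=(t',x')$ satisfies $|x'|<|t'|\inv\leq r^{1/2}<\eps$, so $M\inv z\in\Pi$.

\begin{lem}\label{expands}
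The set $S=\{\mathrm{id},\,M,\,M\inv,\,JM,\,JM\inv\}$ is $3/4$-expanding.
\end{lem}
\begin{proof}
For $0<r<\eps^2$, consider the tori $T_r^\pm=\{|x|=r,\ |t|=r^{\mp5/4}\}$, and put
$$H_r=T_r^+\cup T_r^-\cup JT_r^+\cup JT_r^-\ \subset Y_r.$$
For fixed $x$, the slice of $Y_r$ is a compact subset of the $t$-plane whose boundary lies in $H_r$.
By the maximum principle, $\|f\|_{Y_r}=\|f\|_{H_r}$ for all $f\in\mathcal O(D)$. On the other hand,
$$M^{\pm1}T^\pm_{r^{4/3}}=\{|x|=r,\ |t|=r^{\pm2/3}\}\subset Y_r,$$
so $H_{r^{4/3}}\subset SY_r$. Therefore
\begin{equation}\label{gain}
\|f\|_{H_{r^{4/3}}}\leq\|f\|_{SH_r}.
\end{equation}
By the three-circles theorem on the curves $\zeta\mapsto(c\,\zeta^{\mp5},\zeta^4)$, $|c|=1$, and on their images under $J$,
the function $\log\|f\|_{H_r}$ is convex in $\log r$. Fix $r_0<\eps^2$ and $K=H_{r_0}$. For $r<r_0$ we can write
$\log r=(1-\theta_r)\log r_0+\theta_r\log r^{4/3}$ with $0<\theta_r<3/4$.
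Convexity and (\ref{gain}) give (\ref{three}) for $H_r$ with exponent $\theta_r$, hence with exponent $3/4$.
The sets $H_r$ leave every compact subset of $D$ as $r\to0$.
\end{proof}

By the Main Theorem, $D\notin\cS$.

\medskip
{\bf All automorphisms.} By H.~Cartan's theorem, $\cG=\Aut(D)$ is a Lie group acting properly on $D$. Let $\cG^0$ be its identity component.

\begin{lem}\label{aut}
The group $\cG^0$ is compact, and $G\cG^0$ has finite index in $\cG$.
\end{lem}
\begin{proof}
Let $\sys(z)$ be the infimum of the Kobayashi lengths of the non-contractible loops of $D$ based at $z$. This function is $\cG$-invariant.

It has a positive lower bound on each set $\{\psi\geq c\}$. Indeed, we can assume that $z\in\Pi$, and then $z$ stays in a compact subset of $(\C^*)^2$.
By Lemma~\ref{local} and the convexity of $R$ in logarithmic coordinates, there is a $\delta>0$ such that every loop of $D$ based at such a point,
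of Euclidean length less than $\delta$, is contractible. Moreover the Kobayashi metric of a bounded domain dominates a multiple of the Euclidean one.

Next, $\sys$ tends to $0$ uniformly as $\psi\to-\infty$. Indeed, let $(t,x)\in\Pi$ with $r=|x|$ small.
For $0<|\xi|<r^{4/5}$ we have $|\xi|^{5/4}<|t|<|\xi|^{-5/4}$ and $|\xi/(t-1)|<r^{3/10}$, so $(t,\xi)\in Y_{|\xi|}\subset D$.
In this punctured disk the circle $|\xi|=r$ has length $O(1/\log(1/r))$. It is not contractible in $D$, since $x$ does not vanish on $D$.

Fix $c<\log\eps$ and a point $z_0$ with $\sys(z_0)<\inf_{\{\psi\geq c\}}\sys$. By the two facts above, $\psi$ is bounded below on the orbit $\cG z_0$,
and is less than $c$ there. So this orbit is covered by the $G$-translates of a compact subset of $\Pi$. By properness,
$\cG=GZ$ for a compact set $Z\subset\cG$. As $Z$ meets only finitely many components of $\cG$, the subgroup $G\cG^0$ has finite index.

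Finally, consider the punctured disk $\{-1\}\times\{0<|x|<\eps\}\subset\Pi$. For $g\neq1$, the function $x\circ g$ has no zero on it, and by (\ref{pingpong})
it winds at least $\kappa(g)$ times around the puncture. If $g\in\cG^0$, this winding number is $1$, so $|g|\leq2$.
Thus each component of $\cG$ contains only finitely many elements of $G$. Since $\cG=GZ$, finitely many translates of $Z$ cover $\cG^0$.
\end{proof}

Now let $\varphi\in\Aut(D)$. By Lemma~\ref{aut} there are $k\geq1$ and $g\in G$ with $\varphi^k\in g\cG^0$.
Either $g^2=1$, or $g$ translates along a geodesic of the tree. Doubling $k$ if necessary, we can assume that $g$ preserves a geodesic $\Lambda$.
Let $u$ be given by Lemma~\ref{exhaustion}. Since $\cG^0$ is normal, $\varphi^{kn}\in g^n\cG^0$ for all $n\in\Z$.
So for a compact set $L\subset D$ and $0\leq i<k$, the set $\varphi^{kn+i}L$ lies in the image under $g^n$ of the compact set $\cG^0\varphi^iL$. It follows that
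$$\max_{\varphi^jL}u=O(|j|)\qquad(j\to\pm\infty).$$
By Proposition~\ref{growth} with $a=0$, no finite subset of $\langle\varphi\rangle$ is expanding.
By the Main Theorem, every bundle with fiber $D$, Stein base and monodromy in $\langle\varphi\rangle$ is Stein.\hfill$\square$

\subsection{Proof of Theorem \ref{annulus}.}\label{proof_annulus}
Put $\ell=2\pi^2/m$. Identify the strip $\wt A_m$ with $\BB^1$, sending $0$ to $0$. The translation by $j$ then moves the origin by the distance $|j|\ell$.

If $E_m(D,\varphi)$ is Stein and $\Phi_n$ is $\theta$-expanding, Proposition~\ref{hull} gives $\theta e^{n\ell}\geq1$. Hence $\lambda(\varphi)\leq\ell$.

Assume now that $E_m(D,\varphi)$ is not Stein. In Sect.~\ref{if} we can take
$$\wt B_0=\{|\im w|\leq y\},\qquad Q=\wt B_0\cap\{|\re w|\leq1/2\},$$
for some $0<y<m/4\pi$. Choose $y'$ with $y<y'<m/4\pi$, and $a$ with $\ell<a<\pi/2y$. Following \cite{Zaf2}, we use the hyperbolic cosine to get fast decay on the strip. Let
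$$V_n=\{|\re w|<n,\ |\im w|<y'\},\qquad h_n(w)=-\frac{\re\cosh(aw)}{\cos(ay)\cosh(an)}.$$
Since $\re\cosh(aw)=\cosh(a\re w)\cos(a\im w)$, the harmonic function $h_n$ satisfies the hypotheses of Lemma~\ref{decay} for large $n$, with
$$\Sigma=\{j\in\Z\ |\ |j|\leq n\}\qquad\text{and}\qquad\theta=\theta_n=\frac{\cosh(a/2)}{\cos(ay)\cosh(an)}.$$
So $\Phi_n$ is $\theta_n$-expanding, and $\lambda(\varphi)\geq\lim\frac1n\log(1/\theta_n)=a>\ell$.\hfill$\square$

\section{Open problems.}

\subsection{Dimension of the base.}
The bases produced by Lemma~\ref{ball} have large dimension, and Theorem~\ref{example} shows that annuli cannot replace them.
If a bounded Stein domain is not in $\cS$, must it be the fiber of a non-Stein bundle over some open Riemann surface?

\subsection{Non-flat bundles.}
When $D$ is not hyperbolic, there can be non-flat bundles with fiber $D$, and the Main Theorem says nothing about them.
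Is there a Stein manifold outside $\cS$ for which all flat bundles over Stein bases are Stein?

\subsection{Values of the critical modulus.}
For monomial maps of Reinhardt domains, $e^{\lambda(\varphi)}$ is the modulus of an algebraic unit.
Which values does $\lambda(\varphi)$ take when $\varphi$ is an automorphism of an arbitrary bounded Stein domain?

\end{document}
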